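\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\cw}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\prt}{\partial}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\half}{\tfrac12}
\newcommand{\fin}{\hfill$\square$\medskip}
\newtheorem{prop}{Property}

\title{\bf Gauging quantum $\cw$ algebras at any level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f'$ be a nilpotent element of a simple Lie algebra $\cg$, and let $f$ be
any element of degree $-1$ in a good grading for $f'$. We prove that, at every
level $k$, the algebra $\cw^k(\cg,f')$ is a BRST reduction of $\cw^k(\cg,f)$.
The constrained fields may have any spin and need not close linearly. The
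result applies to all inclusions of Levi subalgebras in all simple Lie
algebras. For $S\ell(n)$ it relates, at every level, any two $\cw$-algebras
whose orbits are comparable in the closure order.
\end{abstract}

\section{Introduction}

Quantum Hamiltonian reduction attaches an algebra $\cw^k(\cg,f)$ to a complex
simple Lie algebra $\cg$, a nilpotent element $f$ and a level $k$
\cite{dBT,KRW,KW}. When $f$ is principal in a subalgebra $\ch$, one also writes
$\cw^k(\cg,\ch)$. A larger orbit requires more constraints, so one may hope to
reach its $\cw$-algebra by constraining the $W$ fields of a smaller orbit.
Delduc, Frappat, Ragoucy and Sorba \cite{DFRS} called this a {\it secondary
reduction}, and established it for the classical algebras with $\cg=S\ell(n)$
and $\ch\subset\ch'$. They left open the quantum case and the other simple Lie
algebras.

Both questions have received partial answers, often under the name of reduction
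by stages. Madsen and Ragoucy \cite{MR} quantized the construction when the
first class constraints for $f$ are among those for $f'$. Following work on
finite $\cw$-algebras \cite{Mor,GJ1}, Genra and Juillard \cite{GJ2} proved a
theorem valid at all levels, under inclusion conditions on the two gradings.
Fasquel and Nakatsuka \cite{FN} relaxed these conditions for integral gradings,
at {\it generic} level, and reached in this way all comparable pairs of orbits
of $S\ell(n)$. Butson and Nair \cite{BN} treat $S\ell(n)$ geometrically, also
at generic level. Iterated reductions along commuting $S\ell(2)$ subalgebras
are studied in \cite{CFLN,CKL,CKLSS}. In \cite{MR,GJ2,FN} the secondary
constraints bear on Kac--Moody currents, and the hypotheses imply that
\begin{equation}
f\ \mbox{ has degree $-1$ in a good grading for }\ f'. \label{hyp}
\end{equation}

We show here that (\ref{hyp}) alone is sufficient, for every $\cg$ and every
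$k$. The two sets of first class constraints need not be nested, and the fields
to be constrained may have any spin. Their algebra is then not linear a priori,
so the existence of a nilpotent BRST operator is part of the result.

The proof moves the grading of $f$ along a segment to that of $f'$, exchanging
constraints on the way. This idea is borrowed from the work of Gomez,
Gourevitch and Sahi on Whittaker models \cite{GGS}; related arguments compare
the good gradings of a single element \cite{BG,AKM}. We realize each exchange
as an exact isomorphism of BRST complexes. The remaining part of the BRST
current is then brought inside the $\cw$-algebra by the usual induction of
deformation theory \cite{GM}. The main point is that the exclusion principle
for the ghosts makes this induction finite. No completion is needed, and no
value of $k$ is excluded.

Section \ref{s2} recalls the BRST construction and section \ref{s3} states the
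result, which is proved in sections \ref{s4} and \ref{s5}. In section \ref{s6}
we apply it to Levi subalgebras, to $S\ell(n)$ and to iterated reductions. Two
examples are given in section \ref{s7}.

\section{BRST complexes: a reminder\label{s2}}

We use the language of vertex algebras, with modes $A_{(n)}$ and brackets
$[A_\lambda B]$. All products are normally ordered. A {\it BRST system} is a
vertex superalgebra $C$ graded by ghost number, with an odd element $Q$ of
ghost number one such that $Q_{(0)}Q\in\prt C$. Its differential is
$d=Q_{(0)}$. Only the class of $Q$ in the Lie superalgebra $C/\prt C$ matters,
and we write $\equiv$ for equality modulo $\prt C$.

Let $\cg$ be graded by real numbers, and let $\chi$ be a linear form vanishing
in degrees $>1$. Put $\omega(a,a')=-\chi([a,a'])$. For a subspace
$\fv\subset\cg_{1/2}$, consider the subalgebra $\fu=\fv\oplus\cg_{>1/2}$, with
homogeneous basis $u_i$ and structure constants ${f_{ij}}^l$. We denote by
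$C(\fu)$ the tensor product of
\begin{itemize}
\item the universal affine algebra of level $k$, with currents $J_a$,
$a\in\cg$;
\item a pair of fermionic ghosts $b_i,c^i$ for each $u_i$;
\item bosons $\Phi_a$, $a\in\fu/\mathrm{rad}(\omega|_\fu)$, with
$[\Phi_a{}_\lambda\Phi_{a'}]=\omega(a,a')$.
\end{itemize}
Its BRST current is
\begin{equation}
Q(\fu)=Q_{st}(\fu)+c^i\big(\Phi_{u_i}-\chi(u_i)\big),\qquad
Q_{st}(\fu)=c^iJ_{u_i}-\half{f_{ij}}^l\,b_lc^ic^j .
\end{equation}
Both $Q(\fu)$ and $Q_{st}(\fu)$ define BRST systems. Indeed the fields
$J_a+\Phi_a-\chi(a)$ represent $\fu$, as do the $J_a$, and there is no anomaly
since $\fu$ has positive degrees. Note that $C(\fu)$ depends on $\fu$ and
$\chi|_\fu$ only.

A semisimple element $x$, with eigenvalues in $\half\mathbb{Z}$, is a {\it good
grading} for $f$ if $f$ has degree $-1$ and the centralizer $\cg^f$ has degrees
$\le0$. Then $\ad f:\cg_j\to\cg_{j-1}$ is onto for $j\le\half$. The Cartan
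generator of an $S\ell(2)$ containing $f$ is an example, called the Dynkin
grading. We write $x(a)$ for the degree of a homogeneous element $a$. With
$\chi=(f|\cdot)$, set $C(f,x)=C(\cg_{>0})$. Its cohomology is $\cw^k(\cg,f)$,
which does not depend on $x$ \cite{AKM,GJ2}. The complex is graded by the
{\it spin}, equal to $1-x(a)$ for $J_a,b_a,\Phi_a$ and to $x(a)$ for $c^a$.

Let $\hat J_a=J_a+{f_{ai}}^jb_jc^i$, where ${f_{ai}}^j$ is the coefficient of
$u_j$ in $[a,u_i]$. We need two known facts, valid for all $k$
(\cite[Theorem 4.1 and its proof]{KW}; see also \cite{dBT,KRW,DSK}).
\begin{itemize}
\item[(a)] The $\hat J_a$ with $x(a)\le0$, the $c^i$ and the $\Phi$'s freely
generate a $d$-stable subalgebra $C^-$. The modes $b_{i(-n)}$ and
$(db_i)_{(-n)}$, $n\ge1$, form a basis of a Lie superalgebra $\fa$, and the map
$U(\fa)\otimes C^-\to C(f,x)$ is bijective.
\item[(b)] The cohomology of $C^-$ lies in ghost number zero, so that
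$\cw^k(\cg,f)$ is a subalgebra of $C^-$. It is freely generated by fields
$W_a=\hat J_a+\dots$ of spin $1-x(a)$, with $a$ in a basis of $\cg^f$. The dots
stand for a differential polynomial in the $\Phi$'s and the $\hat J$'s of lower
spin. The $W_a$ of spin one are Kac--Moody currents for $\cg^f\cap\cg_0$.
\end{itemize}

Finally, $\bar A$ denotes the class of $A$ in the Poisson superalgebra
$C/C_{(-2)}C$. This is the polynomial in the generators obtained by dropping
all derivatives, and we view $\bar J_a$ as the function $(a|J)$ of $J\in\cg$.
Whenever we evaluate $\bar A$ at a point of $\cg$, the ghosts and bosons are
set to zero.

\section{Secondary reduction at any level\label{s3}}

Let $x'$ be a good grading for $f'$, and let $f$ satisfy $[x',f]=-f$. Choose a
good grading $x$ for $f$ which commutes with $x'$. By the graded
Jacobson--Morozov theorem a Dynkin grading with this property exists. By the
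same theorem, whatever the choice of $x$, the element $f$ belongs to an
$S\ell(2)$ whose raising operator $e$ has $x(e)=x'(e)=1$. The decompositions
\begin{equation}
\cg=[e,\cg]\oplus\cg^f=[f,\cg]\oplus\cg^e \label{dec}
\end{equation}
respect both gradings. The space $\cg^e$ is dual to $\cg^f$, so its $x$-degrees
are $\ge0$.

We first put $f'$ in a convenient position. Write $\cg'_j$ for the eigenspaces
of $x'$, and $G'_0$ for the connected group of $\cg'_0$. The orbit $G'_0f'$ is
open and dense in $\cg'_{-1}$, because $[\cg'_0,f']=\cg'_{-1}$. By (\ref{dec}),
the $G'_0$-orbits meeting $f+(\cg^e\cap\cg'_{-1})$ also cover a dense open set.
After conjugating $f'$ we may therefore assume, as we do from now on, that
\begin{equation}
f'\in f+\cg^e . \label{pos}
\end{equation}

This already gives a classical gauge for any $\cg$. The slice $f+\cg^e$ is
transverse to all the orbits it meets, so $[f',\cg]$ has an $x'$-graded
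complement $U\subset\cg^e$. Then $f'+U$ is a Drinfeld--Sokolov gauge for $f'$
\cite{FORTW}, contained in the highest weight gauge $f+\cg^e$. The gauge-fixed
constraints are thus nested, and Property 1 of \cite{DFRS} applies.

For the quantum statement, we call {\it twisted spin} the grading defined as
the spin, with $x'$ in place of $x$. The $W_a$ are chosen homogeneous for both.
We shall constrain the generators of twisted spin at most $\half$. They
correspond to
\begin{equation}
\cR=\cg^f\cap\cg'_{>0}.
\end{equation}
Let $a$ run over a bihomogeneous basis of $\cR$. Let $F$ be generated by a pair
of ghosts $b_a,c^a$ for each $a$, and by a boson $\Psi_a$ for each $a$ with
$x'(a)=\half$. We set $\Psi_a=0$ for the other $a$. These bosons have spin and
twisted spin $\half$, and their non-degenerate pairing is given in section
\ref{s4}.

\begin{prop}\label{main}
For every $k\in\mathbb{C}$, there is a BRST current
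$Q\in\cw^k(\cg,f)\otimes F$ with the following properties.
\begin{itemize}
\item[(i)] Its cohomology vanishes in non-zero ghost number. In ghost number
zero it is isomorphic, as a vertex algebra, to $\cw^k(\cg,f')$.
\item[(ii)] All terms of $Q$ have twisted spin $1$ and spin at most $1$, and
\begin{equation}
Q=\sum_a c^a(T_a+\Psi_a)+\mbox{\rm terms containing some }b_a,
\qquad T_a=W_a+P_a . \label{form}
\end{equation}
Here $P_a$ is a differential polynomial, possibly with a constant term, in the
generators of lower spin than $W_a$, and $\bar T_a(f')=0$.
\end{itemize}
\end{prop}
In other words, the following diagram commutes:
\[
\begin{array}{ccccc}
\cw^k(\cg,0) & & \longrightarrow & & \cw^k(\cg,f')\\
 & \searrow & & \nearrow{\scriptstyle Q} & \\
 & & \cw^k(\cg,f) & &
\end{array}
\]

To interpret (ii), suppose that $x'$ is integral. On the affine space
$f'+(\cg^e\cap\cg'_{\ge0})$, a function of negative twisted spin vanishes and a
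function of twisted spin zero is constant. Hence all the $\bar T_a$ vanish
there. The equations $\bar T_a=0$ are triangular, so they define in $f+\cg^e$
an affine space of the same dimension. They therefore say exactly that the
component of $J$ on $\cg'_{<0}$ is $f'$. This is the Drinfeld--Sokolov
condition, imposed now on the $W$ fields.

\section{Moving the grading\label{s4}}

A {\it quartet} $K$ is a $\beta\gamma$ pair together with a $bc$ pair, with
current $c\beta$. Its cohomology is $\mathbb{C}$. We write $C\simeq C'$ when
two BRST systems become isomorphic after each is tensored with some quartets.

A {\it ghost system} is a finite tensor product $F$ of $\beta\gamma$ pairs of
charge zero and of $bc$ pairs, where each $c$ has a positive integer
{\it charge} and the corresponding $b$ has the opposite charge. Fields outside
$F$ have charge zero. We write $C\prec C'$ when, for some $m,n$ and some ghost
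system $F$,
\begin{equation}
C'\otimes K^{\otimes m}\ \cong\ (B\otimes F,\ Q_B+X),\qquad
B=C\otimes K^{\otimes n}, \label{prec}
\end{equation}
where $Q_B$ is the current of $B$ and all terms of $X$ have positive charge.

This relation is transitive. Indeed, suppose that $C'\prec C''$ with data
$F',X'$, and transport $X'$ by (\ref{prec}). The result has finitely many
terms, each of positive $F'$-charge. Their total charge becomes positive when
the charges of $F'$ are multiplied by a large integer.

We shall prove that $C(f,x)\prec C(f',x')$. The elementary step is the
following, in the notation of section \ref{s2}.

\begin{prop}\label{exch}
Let $a_0,a_1\in\fv$ satisfy $\omega(a_0,a_1)=1$ and $\chi(a_0)=0$. Let
$\fu^\circ$ be the $\omega$-orthogonal of $a_1$ in $\fu$. Then
$C(\fu)\cong C(\fu^\circ)\otimes K$.
\end{prop}

\noindent{\it Proof.}
We have $\fu=\fu^\circ\oplus\mathbb{C}a_0$ and $[\fu,\fu]\subset\fu^\circ$. Put
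$\beta=\Phi_{a_0}$, $\gamma=\Phi_{a_1}$ and $\eta=\omega(a_0,\cdot)$. For
$a\in\fu^\circ$, the fields $\Phi^\circ_a=\Phi_a-\eta(a)\gamma$ commute with
$\beta$ and $\gamma$, and they are the bosons of $C(\fu^\circ)$. Hence
$C(\fu)=C(\fu^\circ)\otimes K$ as vertex algebras, with $K$ generated by
$\beta,\gamma,b_0,c^0$.

Let $i$ run over a basis of $\fu^\circ$, and write $c^\xi=\xi(u_i)c^i$ for a
linear form $\xi$. Then $Q_{st}(\fu)=Q_{st}(\fu^\circ)+c^0\hat J_{a_0}$ and
\begin{equation}
Q(\fu)=Q_{st}(\fu^\circ)+c^i\Phi^\circ_{u_i}+(\gamma c^\eta-c^\chi)
+c^0(\hat J_{a_0}+\beta). \label{Qsplit}
\end{equation}
Since $a_0$ has positive degree, $\hat J_{a_0}$ has zero bracket with itself.
It equals $Q_{st}(\fu)_{(0)}b_0$, so it is closed for $Q_{st}(\fu)$, and
therefore also for $Q_{st}(\fu^\circ)$.

Consider the derivation $D=(\gamma\hat J_{a_0})_{(0)}$. It annihilates
$\gamma,b_0,c^0,\Phi^\circ$ and $\hat J_{a_0}$, while
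\begin{equation}
\begin{array}{ll}
DJ_a=\gamma J_{[a_0,a]}+k(a_0|a)\prt\gamma,\qquad & D\beta=-\hat J_{a_0},\\[1mm]
Db_a=\gamma b_{[a_0,a]}, & Dc^\xi=-\gamma c^{\xi\circ\ad a_0}.
\end{array} \label{D}
\end{equation}
It is nilpotent on the generators, so $e^D$ is an automorphism. We apply it to
the four terms of (\ref{Qsplit}). By skew-symmetry,
\[
DQ_{st}(\fu^\circ)\equiv-Q_{st}(\fu^\circ)_{(0)}(\gamma\hat J_{a_0})=0 .
\]
Both $\Phi^\circ$ and $\eta$ vanish on $[a_0,\fu^\circ]$, so $D$ annihilates
$c^i\Phi^\circ_{u_i}$ and $c^\eta$. From $Dc^\chi=\gamma c^\eta$ we get
$e^D(\gamma c^\eta-c^\chi)=-c^\chi$. Finally $e^D(\hat J_{a_0}+\beta)=\beta$.
Altogether $e^DQ(\fu)\equiv Q(\fu^\circ)+c^0\beta$. \fin

\begin{prop}\label{path}
With the hypotheses and the algebra $F$ of section \ref{s3}, one has
$C(f,x)\prec C(f',x')$ with ghost system $F$.
\end{prop}

\noindent{\it Proof.}
Throughout the proof $\chi=(f'|\cdot)$. Put $y=x'-x$. For $0\le t\le1$, let
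$\cg^t_j$ be the eigenspaces of $x+ty$, and set
\[
\fu_t=\cg^t_{\ge1/2},\qquad \fv_t=\cg^t_{1/2},\qquad \cR_t=\fv_t\cap\cg^f .
\]
The element $f$ has degree $-1$ for all $t$. By (\ref{pos}), the components of
$f'-f$ have $x\ge0$ and $x'=-1$. They thus have $y\le-1$, and their degree for
$x+ty$ is $\ge-t$. So $\chi$ vanishes on $\cg^t_{>1}$, and $C(\fu_t)$ is
defined. Since $f'-f$ is orthogonal to $\fu_0$,
\[
C(\fu_0)=C(f,x),\qquad C(\fu_1)=C(f',x').
\]
As $x\le0$ on $\cg^f$, the space $\cR_t$ has positive $y$-degrees,
$\cR_0=0$, and $\cR=\bigoplus_{t}\cR_t$.

The subalgebra $\fu_t$ is locally constant outside a finite set of values of
$t$. Just before and just after a given $t$, it equals
\[
\fu_{t-0}=\fv_t^{\le0}\oplus\cg^t_{>1/2},\qquad
\fu_{t+0}=\fv_t^{\ge0}\oplus\cg^t_{>1/2},
\]
where the superscripts refer to the $y$-degree. By transitivity, it suffices to
show that
\begin{equation}
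C(\fu_{t-0})\prec C(\fu_t)\quad(t>0),\qquad
C(\fu_t)\simeq C(\fu_{t+0})\quad(t<1). \label{steps}
\end{equation}

{\it The form $\omega$ on $\fv_t$.} Let $\omega_f(a,a')=-(f|[a,a'])$. This form
pairs opposite $y$-degrees, and its radical in $\fv_t$ is $\cR_t$. It is thus
non-degenerate on the complement $S=\fv_t\cap[e,\cg]$, which contains
$\fv_t^{\le0}$. The difference $\omega-\omega_f$ vanishes on $\fv_t$ if $t<1$.
For $t=1$ it only pairs $y$-degrees whose sum is $\ge1$. Note also that
$\chi(S)=0$, because $f'-f$ is orthogonal to $[e,\cg]$ and $f$ to $\fv_t$.

If $s\in S$ is non-zero with highest $y$-degree $m$, there is a $z\in S$ of
$y$-degree $-m$ such that $\omega(s,z)=\omega_f(s,z)\neq0$. So $\omega$ is
non-degenerate on $S$. Each homogeneous $a\in\cR_t$ then has a unique
modification $\tilde a=a+s$, $s\in S$, which is $\omega$-orthogonal to $S$. For
$t<1$ we have $s=0$. If $s\ne0$, the same $z$ gives $\omega(a,z)\neq0$, whence
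$m\le y(a)-1$. Thus
\begin{equation}
\tilde a=a+\mbox{terms of lower $y$-degree}. \label{tilde}
\end{equation}
On the span $\tilde\cR_t$ of the $\tilde a$, the form $\omega$ is zero if
$t<1$. It is non-degenerate if $t=1$, because $x'$ is good for $f'$. In that
case we define $\Psi_a=\Phi_{\tilde a}$.

{\it Exchanges.} Let $L\subset S$ be isotropic, with orthogonal $L^\perp$ in
$\fv_t$. Apply Property \ref{exch} repeatedly, with $a_1\in L$ and $a_0\in S$,
until $L$ lies in the radical of the remaining space. That space always
contains $L^\perp$, so it ends up equal to $L^\perp$. Hence
\[
C(\fu_t)\simeq C(L^\perp\oplus\cg^t_{>1/2}).
\]
For $t<1$ and $L=S^{>0}$ we have $L^\perp=\fv_t^{\ge0}$, which is the second
relation in (\ref{steps}). For $t>0$ take $L=S^{<0}$. Its orthogonal in $S$
contains $S^{\le0}$, and equals it by dimension. So
$C(\fu_t)\simeq C(\fu_{t-0}\oplus\tilde\cR_t)$.

{\it Splitting.} All brackets of $\fu_{t-0}\oplus\tilde\cR_t$ lie in
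$\fu_{t-0}$, and the two summands are $\omega$-orthogonal. Hence
$C(\fu_{t-0}\oplus\tilde\cR_t)=C(\fu_{t-0})\otimes F_t$, where $F_t$ is
generated by the $b_a,c^a,\Psi_a$ with $a\in\cR_t$. Its current is
$Q(\fu_{t-0})$ plus
\begin{equation}
\sum_a c^a\big(\hat J_{\tilde a}-\chi(\tilde a)+\Psi_a\big)
-\half\sum_{a,a'}b_{[\tilde a,\tilde a']}\,c^ac^{a'}, \label{new}
\end{equation}
where $\hat J$ and $b$ involve only the ghosts of $\fu_{t-0}$. With all these
$c^a$ of charge one, (\ref{new}) has positive charge. This is the first
relation in (\ref{steps}), and $F=\bigotimes_tF_t$. \fin

For $f=f'$ the space $\cR$ is zero, and we obtain $C(f,x)\simeq C(f,x')$.

\section{A BRST current for the $W$ fields\label{s5}}

The current $X$ in (\ref{prec}) still involves all the fields of $B$. The next
property will allow us to move it into $\cw^k(\cg,f)\otimes F$.

\begin{prop}\label{transfer}
Let $(B,d)$ be a differential vertex superalgebra graded by ghost number.
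Suppose that it is the increasing union of subcomplexes $B_p$,
$p\in\half\mathbb{Z}$, with
\[
B_p=0\ \ (p<0),\qquad \prt B_p\subset B_{p+1},\qquad
(B_p)_{(n)}B_q\subset B_{p+q-n-1}.
\]
Let $B'$ be a $d$-stable subalgebra such that every $B_p/(B'\cap B_p)$ is
acyclic. Let $F$ be a ghost system, and let $X\in B\otimes F$ have ghost number
one and positive charge, with
\begin{equation}
dX+\half X_{(0)}X\equiv0 . \label{MC}
\end{equation}
Then $d+X_{(0)}$ is conjugate, by an automorphism of $B\otimes F$, to
$d+X'_{(0)}$, where $X'$ lies in $B'\otimes F$ and satisfies the same
conditions there. For the differential $d+X'_{(0)}$, the inclusion
$B'\otimes F\subset B\otimes F$ is an isomorphism in cohomology.
\end{prop}

\noindent{\it Proof.}
Grade $F$ by giving the weight $\half-Mw$ to a generator of charge $w$, each
derivative adding one. Here $M$ is a positive integer. Only finitely many
derivatives of generators have weight $\le0$, and all of them are fermionic.
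By the exclusion principle, the part of $F$ of weight $\le p$ is therefore
finite dimensional for every $p$.

Put $A=B\otimes F$, $A'=B'\otimes F$ and
$A_p=\bigoplus_mB_{p-m}\otimes F[m]$, where $F[m]$ has weight $m$. This
filtration is compatible with $d$, $\prt$ and the products, and {\it only
finitely many charges occur in each $A_p$}. Since $X$ has finitely many terms,
all of positive charge, we can choose $M$ so large that $X\in A_1$.

Let $N=A/A'=(B/B')\otimes F$, with the induced filtration. Each $N_p$ is
$d$-acyclic. In non-zero charge $\prt$ is injective on $F$. It is then
injective on $\mathrm{gr}\,N$ and on $N$, as one sees on the component of
highest $F$-weight. Hence, in non-zero charge, $N_1\cap\prt N=\prt N_0$ and the
complex $N_1/\prt N_0$ is acyclic.

Write $X_n$ for the component of charge $n$, and suppose that $X_m\in A'$ for
all $m<n$. By (\ref{MC}), $dX_n\in A'+\prt A$. The class of $X_n$ in
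$N_1/\prt N_0$ is thus closed, and hence exact. There is therefore a
$Y\in A_1$, of ghost number zero and charge $n$, with
\begin{equation}
X_n-dY\in(A'\cap A_1)+\prt A_0 . \label{Y}
\end{equation}
The derivation $Y_{(0)}$ preserves each $A_p$ and raises the charge, so it is
nilpotent on each $A_p$. The automorphism $\exp Y_{(0)}$ conjugates
$d+X_{(0)}$ into the operator of the same form in which $X$ is replaced by
\begin{equation}
e^{Y_{(0)}}X-\sum_{l\ge0}\frac{(Y_{(0)})^l\,dY}{(l+1)!}\ \in A_1 .
\label{gauge}
\end{equation}
This is a gauge transformation in the differential Lie superalgebra
$A/\prt A$, so it preserves (\ref{MC}). It leaves the charges $<n$ unchanged
and replaces $X_n$ by $X_n-dY$. After dropping a total derivative, the
components of charge $\le n$ lie in $A'$. The charges in $A_1$ being bounded,
we reach an $X'\in A'\cap A_1$ in finitely many steps. It satisfies (\ref{MC})
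in $A'$, since $\prt$ is injective on $N$ in positive charge.

Finally, $d+X'_{(0)}$ acts on $N_p$. This space has a finite filtration by the
charge, and on the quotients the differential reduces to $d$. So each $N_p$ is
acyclic for $d+X'_{(0)}$, and so is their union $N$. \fin

\noindent{\it Proof of Property \ref{main}(i).}
We start from (\ref{prec}), with $C=C(f,x)$ and $C'=C(f',x')$, and apply
Property \ref{transfer} twice.

First take $B=C(f,x)\otimes K^{\otimes n}$ and $B'=C^-$. Give the generators
the {\it heights}
\[
J_a:\ \max(1,1-x(a)),\qquad b_i:\ 1,\qquad c^i:\ 0,\qquad
\Phi\mbox{ and quartets}:\ \half ,
\]
each derivative adding one. Let $B_p$ be the span of the monomials of height
$\le p$. It is finite dimensional. The brackets of the generators are linear
and $j\mapsto\max(0,-j)$ is subadditive, so this filtration is compatible with
the products. It is $d$-stable because $Q_B\in B_1$.

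Now give to $\hat J_a$ and $db_i$ the heights of $J_a$ and $J_{u_i}$. By fact
(a), the ordered monomials of $U(\fa)\otimes C^-\otimes K^{\otimes n}$ form a
basis of $B$. Those of height $\le p$ lie in $B_p$, and their number is
$\dim B_p$. Hence $B=U(\fa)\otimes C^-\otimes K^{\otimes n}$ as filtered
complexes. The complexes $U(\fa)$ and $K$ are graded by the height. Their
cohomology is $\mathbb{C}$, in height zero; for $U(\fa)$ this holds because
$\fa$ is acyclic. So $B_p/(C^-\cap B_p)$ is acyclic, and we can move $X$ into
$C^-\otimes F$.

Next take $B=C^-$, filtered by the spin, which is non-negative there, and
$B'=\cw^k(\cg,f)$. The hypothesis holds by fact (b). We obtain a current
$Q\in\cw^k(\cg,f)\otimes F$. As $d$ vanishes on this algebra, (\ref{MC}) says
that $Q$ is a BRST current. Every map used is a morphism of vertex algebras
and an isomorphism in cohomology. The cohomology of $Q$ is therefore that of
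$C(f',x')$. \fin

\noindent{\it Proof of Property \ref{main}(ii).}
We follow $X$ through the construction, composing the steps (\ref{steps}) from
$t=1$ down to $t=0$. A splitting adds (\ref{new}) to $X$. An exchange
transforms $X$ by $e^{\pm D}$, after a quartet has been adjoined if necessary.
The transformations (\ref{gauge}) come last. Ghosts belonging to the same
$\cR_t$ have the same charge. The exchanges at $t=1$ precede the first
splitting and do not affect $X$. We give their quartets spin and twisted spin
$\half$.

{\it Gradings.} By (\ref{tilde}), the terms (\ref{new}) have twisted spin $1$
and spin $\le1$. For $t<1$ we choose $a_0$ and $a_1$ bihomogeneous, so that $D$
preserves both gradings. Equation (\ref{Y}) splits according to the two
gradings, and according to the number of factors of each generator of $F$. We
keep in $Y$ only the components which occur in $X_n$ modulo $A'$. Then $X$ and
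$Y$ always have twisted spin $1$ and spin $\le1$. By the same induction,
neither $Y$ nor $X-\sum c^a\Psi_a$ contains a $\Psi_a$ or a $b_a$ with
$a\in\cR_1$.

A term of $Q$ without antighost contains exactly one ghost. After integrating
by parts, $Q$ thus has the shape (\ref{form}) with some $T_a\in\cw^k(\cg,f)$
of spin $\le1-x(a)$. It remains to identify these fields.

{\it Leading terms.} At each step, write the class of the total current as
$\sum_Ic^I\tau_I$ plus terms at least cubic in the ghosts, where $I$ runs over
all the ghosts. Let $\tau_a^{top}$ be the component of $\tau_a$ of spin
$1-x(a)$. It vanishes at $f$, as does any bihomogeneous function whose spin or
twisted spin is non-zero. We claim that
\begin{equation}
\tau_a(f')=0,\qquad
\tau_a^{top}(f+z)=(a|z)+O(z^2)\quad\mbox{for }z\in\cg^e. \label{claim}
\end{equation}

When $c^a$ is split off, $\tau_a=(\tilde a|J-f')+\Psi_a$ and
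$\tau_a^{top}=(a|J)$. By (\ref{D}), an exchange acts on these functions through
the flow of
\[
\delta J_{a'}=\gamma J_{[a_0,a']},\qquad \delta\beta=-J_{a_0}.
\]
This flow fixes the points $f$ and $f'$, since $(a_0|f)=(a_0|f')=0$. Its
linearization at $f$ preserves $(a|J)$, since $(f|[a_0,a])=0$ for $a\in\cg^f$.
So the value $\tau_a(f')$ and the differential of $\tau_a^{top}$ at $f$ do not
change, and (\ref{claim}) holds when we reach (\ref{prec}).

In (\ref{gauge}), $Y$ has ghost number zero and positive charge. Up to terms at
least quartic in the ghosts, $\bar Y=\sum m_I^{I'}c^Ib_{I'}$, where $c^I$ has
larger charge than $c^{I'}$. Thus $\tau_a$ changes by a sum of terms
$m\,\tau_I$, with $c^I$ of smaller charge than $c^a$. There are two cases.
\begin{itemize}
\item If $c^I$ belongs to $C(f,x)\otimes K^{\otimes n}$, then $\tau_I$ is
$(u_i|J-f)+\Phi_{u_i}$ or a $\beta$. It vanishes on $f+\cg^e$.
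\item Otherwise $I=a'$, and $a,a'$ belong to different spaces $\cR_t$. They
then have different bidegrees. The contribution to $\tau_a^{top}$ is
$\tau_{a'}^{top}$ times a function of non-zero bidegree, so it vanishes to
second order at $f$. Moreover $\tau_{a'}(f')=0$.
\end{itemize}
This proves (\ref{claim}). At the end, $\tau_a=\bar T_a+\Psi_a$. By fact (b),
$\bar W_{a'}(f+z)=(a'|z)+O(z^2)$ for every $a'\in\cg^f$. Since $\cg^f$ is dual
to $\cg^e$, (\ref{claim}) shows that $T_a-W_a$ involves only generators of
lower spin than $W_a$. \fin

\section{Chains of $\cw$-algebras\label{s6}}

All the statements of this section hold for every $k$. The first one extends
the result of \cite{DFRS} to the quantum case and to all simple Lie algebras.

\begin{prop}\label{levi}
Let $\ch'$ be a semisimple subalgebra of $\cg$, and let $\ch$ be the subalgebra
defined by any subset of the simple roots of $\ch'$. Then $\cw^k(\cg,\ch')$ is
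a secondary reduction of $\cw^k(\cg,\ch)$, in the sense of Property \ref{main}.
\end{prop}
Indeed, $f'$ is the sum of the negative simple root vectors of $\ch'$, and $f$
is a partial sum. Each of these vectors has degree $-1$ in the Dynkin grading
of $f'$. In particular, the property applies to the semisimple parts of any two
nested Levi subalgebras of $\cg$.

When only currents are constrained, $Q$ can be written down completely.

\begin{prop}\label{lin}
If $x=0$ on $\cR$, the current of Property \ref{main} is
\begin{equation}
Q=\sum_ac^a\big(W_a-(f'|a)+\Psi_a\big)
-\half\sum_{a,a'}b_{[a,a']}\,c^ac^{a'}, \label{Qlin}
\end{equation}
and $[\Psi_a{}_\lambda\Psi_{a'}]=-(f'|[a,a'])$.
\end{prop}

\noindent{\it Proof.}
No generator has spin less than one, so $P_a$ is a constant. It is fixed by
$\bar T_a(f')=0$. The $b_a$ have spin $1$ and the $c^a$ have spin $0$. The only
possible terms with an antighost are then $bcc$ terms with constant
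coefficients. In the relation $\{\bar Q,\bar Q\}=0$, the terms $ccW$ determine
these coefficients, and the terms $cc$ determine the pairing of the $\Psi_a$.
\fin

We now turn to $S\ell(n)$, whose orbits are labelled by the partitions of $n$.
The closure order is the dominance order. It is generated by the {\it
elementary moves}, which replace two parts $(p,q)$, with $p\ge q+2$ and
$q\ge0$, by $(p-1,q+1)$.

\begin{prop}\label{sln}
Let $\pi\le\pi'$ be partitions of $n$. Then $\cw^k(S\ell(n),\pi')$ is the whole
cohomology of a single BRST current in the product of $\cw^k(S\ell(n),\pi)$
with $bc$ pairs. For an elementary move, this current is
$\sum_ac^a(W_a-(f'|a))$ with commuting $W_a$.
\end{prop}

\noindent{\it Proof.}
Suppose first that $\pi$ comes from $\pi'$ by an elementary move. Represent a
Jordan block of degree $-1$ in a graded vector space by the interval of degrees
that it occupies. A homogeneous map from a block $[l,r]$ to a block $[l',r']$,
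commuting with the nilpotent operator, has degree at most
$\min(l'-l,r'-r)$. Nested intervals therefore define a good grading; these are
the pyramids of \cite{EK}.

Place each part $m$ of $\pi'$ on $[0,m-1]$ if $m\ge p$, and on $[1,m]$ if
$m<p$. These intervals are nested, and they define $f'$ and $x'$. The pairs
\[
[0,p-1],\ [1,q]\qquad\mbox{and}\qquad[0,q],\ [1,p-1]
\]
cover the same degrees with the same multiplicities. Replacing the first by
the second gives an $f$ of type $\pi$ and degree $-1$ on the same graded space.
So (\ref{hyp}) holds.

Define $x$ by shifting the block $[0,q]$ to $[1,q+1]$. The intervals are nested
again, so $x$ is good for $f$. By the bound above, $\cR$ consists of maps of
$x'$-degree one from the block $[0,q]$ to blocks $[1,m]$. These maps commute
with each other and have $x=0$, so Property \ref{lin} applies.

In general, join $\pi'$ to $\pi$ by elementary moves. Property \ref{path}, the
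remark which follows it and transitivity give $C(\pi)\prec C(\pi')$ for the
Dynkin complexes. The ghost system has no bosons, since each $x'$ is integral.
The proof of Property \ref{main}(i) used only this relation, so it applies.
\fin

The reductions for $S\ell(n)$ obtained at generic level in \cite{FN} thus exist
at all levels, including the admissible and critical ones.

Finally, take two commuting $S\ell(2)$ subalgebras of $\cg$, with lowering
operators $f,f_0$ and Dynkin gradings $x,x_0$. The algebra $\cw^k(\cg,f)$
contains the currents of the centralizer of the first $S\ell(2)$. We may apply
to these currents the ordinary reduction $H_{f_0}$.

\begin{prop}\label{iter}
Suppose that every multiplet of spins $(j,j_0)$ in $\cg$ with $j>0$ satisfies
$j_0\le j$. Then $H_{f_0}\big(\cw^k(\cg,f)\big)\cong\cw^k(\cg,f+f_0)$.
\end{prop}

\noindent{\it Proof.}
Take $f'=f+f_0$ and $x'=x+x_0$. Then (\ref{hyp}) and (\ref{pos}) hold. In a
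multiplet $(j,j_0)$, the vectors of $\cg^f$ have $x'\le j_0-j$. So $\cR$ is the
part of the centralizer of the first $S\ell(2)$ on which $x_0>0$, and
(\ref{Qlin}) is the current which defines $H_{f_0}$. \fin

For instance, let $n_1\ge\dots\ge n_r$ be a partition of $n$. Let $f$ consist
of its first $s$ Jordan blocks, and $f_0$ of the others. The multiplets with
both spins non-zero have $2j+1=n_i$ and $2j_0+1=n_{i'}$ with $i\le s<i'$, so
the hypothesis holds. This proves the isomorphism of vertex algebras in
Conjecture 4 of \cite{GJ2}. Adding one block at a time, we also find that every
$\cw^k(S\ell(n),\pi)$ results from successive hook-type reductions of the
affine algebra, as conjectured in \cite{CFLN}.

\section{Two examples: $S\ell(4)$ and $G_2$\label{s7}}

Take $\cg=S\ell(4)$, $f=E_{21}+E_{43}$ and $f'=f+E_{32}$, with their Dynkin
gradings. Then
\[
x+ty=\mathrm{diag}\big(\half+t,\,-\half+t,\,\half-t,\,-\half-t\big).
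\]
The currents $E_{12},E_{34},E_{14}$ are constrained for all $t$. The other
constraints change at two values of $t$:
\[
\begin{array}{c|c|c|c|c}
t & \mbox{exchange} & \cR_t & \mbox{spin} & \mbox{twisted spin}\\ \hline
1/4 & E_{32}\to E_{13}-E_{24} & E_{13}+E_{24} & 1 & -1\\
3/4 & \mbox{none} & E_{23} & 2 & 0
\end{array}
\]
The current $E_{32}$ is constrained for $f$ but not for $f'$, so the first
class constraints are not nested. Call $W_1,W_2$ the two generators in the
table, and $J^0$ the Cartan current of $\cw^k(\cg,f)$. Property \ref{main}(ii)
gives $T_1=W_1$, and $T_2=W_2-1$ once multiples of $J^0W_1$ and $\prt W_1$ are
absorbed in $W_2$. This quantizes, in one step, the reduction from
$\cw[S\ell(4),2S\ell(2)]$ to $\cw[S\ell(4)]$ computed in \cite{DFRS}.

Now let $\cg=G_2$, with simple roots $\alpha_1$ (short) and $\alpha_2$ (long).
Take $f=E_{-\alpha_1}$ and the principal element $f'=f+E_{-\alpha_2}$. Then
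$\cR$ is spanned by $E_{3\alpha_1+2\alpha_2}$ and $E_{\alpha_2}$, whose
generators have spins $1$ and $5/2$. We obtain the principal algebra by setting
the first to zero and the second to a non-zero constant.

The hypotheses of \cite{GJ2,FN} require $f'-f$ to have $x$-degree zero. Here
$\cg^f$ contains $E_{\pm(3\alpha_1+2\alpha_2)}$, so $x$ must be the Dynkin
grading, and this degree is $3/2$. Nor can those theorems be applied in two
steps. The only intermediate orbit is the subregular one, and it does not meet
$\cg'_{-1}$.

\section{Conclusion}

The single condition (\ref{hyp}) ensures that $\cw^k(\cg,f')$ is a BRST
reduction of $\cw^k(\cg,f)$, for any simple Lie algebra and at any level. The
constraints bear on the generators of twisted spin at most $\half$, and the
BRST current is obtained in finitely many steps. For $S\ell(n)$, chains of such
reductions exhaust the closure order.

In other types the closure order is not exhausted. If $f$ is distinguished, the
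centralizer of its $S\ell(2)$ in $\cg$ is zero, and (\ref{hyp}) forces $f'$ to
be conjugate to $f$. Our method therefore says nothing about the passage from
the subregular to the principal algebra in type $E$, for instance.

We have considered only the universal algebras. Modules, which are treated at
generic level in \cite{FN}, and simple quotients remain to be studied. The same
is true of superalgebras, where odd constraints have bosonic ghosts and the
finiteness argument of Property \ref{transfer} would have to be replaced.

\end{document}
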